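\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\title[Exceptional zeros in congruence families]{Exceptional zeros of $\mathrm{GL}_n\times\mathrm{GL}_{n'}$ Rankin--Selberg $L$-functions in congruence families}
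\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a CM field, and let $\pi$ and $\pi'$ be conjugate self-dual, regular algebraic, cuspidal automorphic representations of $\GL_n(\mathbb{A}_F)$ and $\GL_{n'}(\mathbb{A}_F)$ of generic weight. Let each vary, in both weight and level, among the potentially diagonalizable lifts of a residual Galois representation with large image. We prove that $L(s,\pi\times(\pi'\otimes\chi))$ has a standard zero-free region with no Landau--Siegel zero, uniformly in $\pi$, $\pi'$, and the idele class character $\chi$. The case $\pi'=\wt\pi$ extends the Hoffstein--Lockhart lower bound for the adjoint $L$-function to these families in every rank. The proof does not use the automorphy of the adjoint lift.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

For a number field $F$, let $\fF_n$ denote the set of unitary cuspidal automorphic representations of $\GL_n(\mathbb{A}_F)$. We write $C(\pi)$ for the analytic conductor of $\pi\in\fF_n$ and $\wt\pi$ for its contragredient, and we write $\pi\sim\pi'$ if $\pi'$ is a twist of $\pi$ by an element of $\fF_1$. One expects that every Rankin--Selberg $L$-function satisfies
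\begin{equation}\label{eq:goal}
L(\sigma,\pi\times\pi')\neq0,\qquad \sigma\geq 1-c/\log(C(\pi)C(\pi')).
\end{equation}
Since $\pi'$ may be twisted by $|\cdot|^{it}$, this is a zero-free region of de la Vall\'ee Poussin's shape at every height. If \eqref{eq:goal} holds with one constant $c>0$ throughout a family of pairs, then we say that the family has \emph{no exceptional zero}.

The case $\pi'=\wt\pi$ is especially important, because the residue of $L(s,\pi\times\wt\pi)$ at $s=1$ governs the Petersson norm of a Whittaker-normalized cusp form. For $n=2$, it was treated by Hoffstein and Lockhart and by Goldfeld, Hoffstein, and Lieman \cite{HL}. Hoffstein and Ramakrishnan \cite{HR} showed that Langlands functoriality would remove exceptional zeros in higher rank. The main unconditional results are as follows.

\begin{proposition}\label{prop:known}
Let $(\pi,\pi')\in\fF_n\times\fF_{n'}$.
\begin{enumerate}[(i)]
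\item \cite{Brumley} We have $L(\sigma,\pi\times\pi')\neq0$ for $\sigma\geq1-(C(\pi)C(\pi'))^{-A}$, where $A=A(n,n',F)$.
\item \cite{HarcosThorner,ThornerPower} For each $\eps>0$, there is an ineffective constant $c=c(n,F,\pi',\eps)>0$ such that $L(\sigma,\pi\times\pi')\neq0$ for $\sigma\geq1-cC(\pi)^{-\eps}$.
\item \cite{HumphriesThorner} There is a constant $c=c(n,[F:\Q])>0$ such that $L(\sigma+it,\pi\times\wt\pi)\neq0$ for $t\neq0$ and $\sigma\geq1-c/\log(C(\pi)(|t|+3))$.
\item Apart from zeros of quadratic or trivial Hecke $L$-functions, there is no exceptional zero when $n=n'=2$ \cite{RW}, when $\pi$ and $\pi'$ are twists of symmetric square lifts from $\GL_2$ \cite{Thorner}, or when they are finite order twists of symmetric powers of non-CM regular algebraic Hilbert cusp forms \cite{ThornerST}.
\end{enumerate}
\end{proposition}

Thorner and Zhao \cite{TZ} added several families to (iv), each involving a lift from $\GL_2$ or a representation with a self-twist. Part (ii) requires one factor to be fixed, so it says nothing about $L(s,\pi\times\wt\pi)$ as $\pi$ varies. When $n\geq4$ and $\pi$ does not come from a smaller group, the best available bound for the real zeros of an individual $L(s,\pi\times\wt\pi)$ appears to be the polynomial bound (i).

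We prove \eqref{eq:goal} for families of such representations in every rank. Let $F$ be an imaginary CM field with complex conjugation $\mathsf{c}$. We call $\pi\in\fF_n$ \emph{polarized} if $\pi^{\mathsf c}=\wt\pi$ and $\pi$ is regular algebraic. The second condition means that the parameter of $\pi$ at each archimedean place is
\[
z\longmapsto\operatorname{diag}\big((z/\ov z)^{k_1},\dots,(z/\ov z)^{k_n}\big)
\]
with distinct $k_1,\dots,k_n\in\frac{n-1}{2}+\mathbb{Z}$. These are the representations that arise from cohomological automorphic forms on unitary groups. We say that $\pi$ has \emph{generic weight} if, at each archimedean place, the sums
\[
k_{i_1}+\dots+k_{i_{n+1}},\qquad 1\leq i_1\leq\dots\leq i_{n+1}\leq n,
\]
are pairwise distinct. This excludes finitely many hyperplanes of weights.

For each prime $\ell$ and each isomorphism $\iota\colon\ov{\Q}_\ell\to\mathbb{C}$, a polarized $\pi$ has a Galois representation $r_\iota(\pi)\colon G_F\to\GL_n(\ov{\Q}_\ell)$. Let $\ov r\colon G_F\to\GL_n(\ov{\mathbb F}_\ell)$ be a continuous representation, and suppose that
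\begin{equation}\label{eq:large}
\ell>4^n,\qquad \zeta_\ell\notin F,\qquad \ov r(G_F)\supseteq\SL_n(\mathbb{F}_\ell).
\end{equation}
The \emph{congruence family} $\sH(\ov r)$ is the set of polarized $\pi\in\fF_n$ of generic weight such that, for some $\iota$, the representation $r_\iota(\pi)$ lifts $\ov r$ and is potentially diagonalizable at the places above $\ell$. The last condition holds in the ordinary potentially crystalline case and in the Fontaine--Laffaille case \cite[Lemma 1.4.3]{BLGGT}. No bound is placed on the weight or the level.

\begin{theorem}\label{thm:main}
Let $F$ be an imaginary CM field, let $n\geq3$ and $n'\geq2$, and let $\sH\subseteq\fF_n$ and $\sH'\subseteq\fF_{n'}$ be congruence families. There exists a constant $c_1=c_1(\sH,\sH')>0$ such that for all $(\pi,\pi',\chi)\in\sH\times\sH'\times\fF_1$,
\[
L(\sigma,\pi\times(\pi'\otimes\chi))\neq0,\qquad \sigma\geq1-c_1/\log(C(\pi)C(\pi')C(\chi)).
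\]
\end{theorem}

The contragredients of the members of a congruence family form a congruence family, so Theorem \ref{thm:main} includes $L(s,\pi\times\wt\pi)$.

\begin{corollary}\label{cor}
With the notation of Theorem \ref{thm:main}, every $\pi\in\sH$ satisfies
\[
\frac{1}{\log C(\pi)}\ll_{\sH}\operatorname*{Res}_{s=1}L(s,\pi\times\wt\pi)\ll_{\sH}(\log C(\pi))^{n^2-1}.
\]
If $L(s,\pi\times(\pi'\otimes\chi))$ is entire, then $|L(1,\pi\times(\pi'\otimes\chi))|\gg_{\sH,\sH'}(\log(C(\pi)C(\pi')C(\chi)))^{-nn'}$.
\end{corollary}

When only $\chi$ varies, a local condition can replace the hypothesis on residual representations.

\begin{theorem}\label{thm:twist}
Let $F$ be an imaginary CM field, $n\geq3$, and $n'\geq2$. Let $\pi\in\fF_n$ and $\pi'\in\fF_{n'}$ be polarized of generic weight, and suppose that each is a twist of the Steinberg representation at some finite place. There exists $c_2=c_2(\pi,\pi')>0$ such that $L(\sigma,\pi\times(\pi'\otimes\chi))\neq0$ for all $\chi\in\fF_1$ and $\sigma\geq1-c_2/\log C(\chi)$.
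\end{theorem}

\begin{remarks}
\begin{enumerate}
\item We assume no relation between $\pi$ and $\pi'$. They may have the same weight, be congruent, or be equal or dual up to twist, so $r_\iota(\pi)\otimes r_\iota(\pi')$ need not be regular or irreducible.
\item If the residual representation $\ov r$ of a Hida family satisfies \eqref{eq:large}, then $\sH(\ov r)$ contains its potentially crystalline classical points of generic weight, together with their $\mathrm{Aut}(\mathbb{C})$-conjugates. Over suitable CM fields, congruence families of unbounded weight and level exist in every rank; combine \cite[Appendix A]{EG} with \cite[Theorem 4.4.1]{BLGGT}.
\item We do not prove \eqref{eq:goal} in general. Our method does not reach Maass forms, self-dual representations, or non-generic weights, and $c_1$ depends on the residual representations. That dependence enters only through one auxiliary number field; see Theorem \ref{thm:K}.
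\item The main step, Proposition \ref{prop:key}, holds over every number field. It deduces the absence of exceptional zeros for $L(s,\pi\times\wt\pi)$ from the potential automorphy of the symmetric and exterior powers of $\pi$ of degree at most $n$.
\item We use the recent exclusion of Landau--Siegel zeros for Dirichlet $L$-functions \cite{OpenAI}. In Theorems \ref{thm:main} and \ref{thm:twist}, it is needed only when the $L$-function has a translate of a quadratic Hecke $L$-function as a factor. In particular, the bounds for the residue in Corollary \ref{cor} do not depend on it.
\end{enumerate}
\end{remarks}

\section{Properties of $L$-functions and Galois representations}

Unless we indicate otherwise, implied constants depend only on the ranks of the representations, the degrees of the number fields, and the implied constants in the hypotheses.

\subsection{Rankin--Selberg $L$-functions}\label{sec:RS}

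Let $M$ be a number field with absolute discriminant $D_M$, and let $q_w$ be the norm of a finite place $w$ of $M$. Let $\tau$ be a unitary cuspidal representation of $\GL_N(\mathbb{A}_M)$, with conductor of norm $N_\tau$ and archimedean parameters $\mu_{j,\tau}(w)$. Its analytic conductor is
\[
C(\tau)=D_M^NN_\tau\prod_{w\mid\infty}\prod_{j=1}^N(|\mu_{j,\tau}(w)|+3)^{[M_w:\mathbb{R}]}.
\]
All cuspidal representations below are tempered at every place. If $\tau_w$ is unramified, then its Satake parameter $A_\tau(w)$ is therefore a unitary matrix, and we put $a_\tau(w^j)=\tr A_\tau(w)^j$.

We refer to \cite{JPSS} and \cite[Section 2]{Thorner} for the following facts. The completion of $L(s,\tau\times\wt\tau')$ has order $1$ and satisfies the usual functional equation. It is entire unless $\tau=\tau'\otimes|\cdot|^{it}$ for some $t\in\mathbb{R}$, in which case it has simple poles at $1-it$ and $-it$. Its zeros lie in $0<\re(s)<1$. Finally, $\log C(\tau\times\wt\tau')\ll\log(C(\tau)C(\tau'))$.

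\subsection{Mean values and zeros near $s=1$}\label{sec:means}

Fix a number field $F$, a number $Q\geq3$, and a finite set $S$ of places of $F$ that contains those above $2$ and $\infty$ and satisfies $\sum_{v\in S,\,v\nmid\infty}\log q_v\ll\log Q$. Let $M/F$ be a finite extension. We call a cuspidal representation $\tau$ over $M$ \emph{controlled} if it is tempered, it is unramified at the places not above $S$, and $\log C(\tau)\ll\log Q$.

Let $0<\eps\leq1$, and put $\delta=\eps/\log Q$. For a bounded function $f$ on the powers of the places of $M$ not above $S$, define
\[
E_M(f)=\delta\sum_{w\nmid S}\sum_{j\geq1}\frac{f(w^j)\log q_w}{q_w^{j(1+\delta)}}.
\]
Suppose that $F\subseteq M_0\subseteq M$. If $w$ lies over the place $v$ of $M_0$ with residue degree $d_w$, then we regard a function $f$ over $M_0$ as a function over $M$ by setting $f(w^j)=f(v^{jd_w})$. Since $\sum_{w\mid v}d_w\leq[M:M_0]$, we have
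\begin{equation}\label{eq:up}
E_M(f)\leq[M:M_0]\,E_{M_0}(f)\qquad\text{if }f\geq0.
\end{equation}
The same comparison with $\Q$ shows that $E_M(1)\leq[M:\Q]$.

\begin{lemma}\label{lem:RS}
Let $\tau$ and $\tau'$ be controlled. Put $P=\delta^2/(\delta^2+t^2)$ if $\tau=\tau'\otimes|\cdot|^{it}$, and put $P=0$ if there is no such $t$. Then
\begin{equation}\label{eq:RS}
\re E_M(a_\tau\ov{a_{\tau'}})=P-\sum_\rho\re\frac{\delta}{1+\delta-\rho}+O(\eps),
\end{equation}
where $\rho$ runs over the nontrivial zeros of $L(s,\tau\times\wt\tau')$. Each term of the sum over $\rho$ is positive. If every $\rho$ satisfies $|1-\rho|\gg1/\log Q$, then the sum is $O(\eps)$.
\end{lemma}

\begin{proof}
Take the real part of the logarithmic derivative of the Hadamard product \cite[Theorem 5.6]{IK} at $s=1+\delta$, and multiply by $\delta$. The conductor, the gamma factors, the possible pole at $-it$, and the Euler factors above $S$ contribute $O(\delta\log Q)=O(\eps)$. This proves \eqref{eq:RS}.

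Put $\delta_1=1/\log Q$. The case $\eps=1$ of \eqref{eq:RS} gives $\sum_\rho\re(1+\delta_1-\rho)^{-1}\ll\log Q$. If $|1-\rho|\gg\delta_1$, then $\re(1+\delta-\rho)^{-1}\ll\re(1+\delta_1-\rho)^{-1}$, and the last claim follows.
\end{proof}

\begin{lemma}\label{lem:mass}
If $\log D_M\ll\log Q$, then $E_M(1)=1+O(\eps)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:RS}, it suffices to show that the zeros of $\zeta_M(s)$ satisfy $|1-\rho|\gg1/\log Q$. We may assume that $d=[M:\Q]>1$. Stark \cite[Lemmas 3 and 8]{Stark} proved that a zero with $|1-\rho|\leq1/(4\,d!\log D_M)$ is real and is a zero of the zeta function of a quadratic subfield of $M$. By \cite{OpenAI}, there is an absolute constant $c>0$ such that every real zero $\beta\in(0,1)$ of a primitive real Dirichlet $L$-function of conductor $q\geq3$ satisfies $(1-\beta)\log q\geq c$. The lemma follows.
\end{proof}

If the implied constant is allowed to depend on $M$, then Lemma \ref{lem:mass} needs neither \cite{Stark} nor \cite{OpenAI}.

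\subsection{Symmetric and exterior square $L$-functions}

Let $\tau$ be a tempered cuspidal representation of $\GL_N(\mathbb{A}_M)$ with $N\geq2$. Suppose that $\wt\tau=\tau\otimes\xi$, and let $T\in\{\Sym^2,\wedge^2\}$. We need three facts about the partial $L$-function $L^S(s)=L^S(s,\tau;T\otimes\xi)$.
\begin{enumerate}[(a)]
\item The function $s(s-1)L^S(s)$ is entire. See Takeda \cite[Theorem 7.1]{Takeda} for $\Sym^2$ and Belt \cite{Belt} for $\wedge^2$.
\item It has finite order \cite{GL}.
\item We have $L^S(s)=L^S(1-s,\wt\tau;T\otimes\ov\xi)\prod_{w\mid S}\gamma_w(s)$ by \cite{Shahidi}. Up to a constant of modulus $1$, the factor $\gamma_w(s)$ is the Artin $\gamma$-factor of $(T\circ\phi_w)\otimes\xi_w$, where $\phi_w$ is the parameter of $\tau_w$ \cite{Henniart,Shahidi,She}.
\end{enumerate}

\begin{lemma}\label{lem:square}
Let $\tau$ and $\xi$ be controlled, with $\wt\tau=\tau\otimes\xi$. Put $a_\tau^{(2)}(w^j)=a_\tau(w^{2j})$. For either choice of sign,
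\[
\re E_M\big(a_\xi\,(a_\tau^2\pm a_\tau^{(2)})\big)\leq2+O(\eps).
\]
\end{lemma}

\begin{proof}
The left side equals $-2\delta\re\,((L^S)'/L^S)(1+\delta)$, with $T=\Sym^2$ for the plus sign and $T=\wedge^2$ for the minus sign. Put $G(s)=s(s-1)L^S(s)$.

The representation $(T\circ\phi_w)\otimes\xi_w$ is a tempered direct summand of $\phi_w\otimes\phi_w^\vee$. Hence (c) and Stirling's formula give $|G(s)|\leq(Q(|s|+2))^{O(1)}$ on the line $\re(s)=-5/2$. The same bound is trivial for $\re(s)\geq2$, and also $|G(2)|\gg1$. By (a), (b), and the Phragm\'en--Lindel\"of principle, $|G(s)/G(2)|\leq Q^{O(1)}$ for $|s-2|\leq4$. Landau's lemma \cite[Section 3.9]{Titchmarsh} now gives
\[
\frac{G'}{G}(1+\delta)=\sum_{\substack{G(\rho)=0\\|\rho-2|\leq2}}\frac{1}{1+\delta-\rho}+O(\log Q).
\]
Every zero of $G$ has real part at most $1$. Therefore $-\re\,((L^S)'/L^S)(1+\delta)\leq1/\delta+O(\log Q)$.
\end{proof}

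\subsection{Symmetric and exterior power lifts}

Define
\[
\sR_n=\{\Sym^k:1\leq k\leq n+1\}\cup\{\wedge^k:1\leq k\leq n\}.
\]
Let $\pi\in\fF_n$ be tempered, with local parameters $\phi_v$, and let $R\in\sR_n$. We say that $R(\pi)$ is \emph{cuspidal over $M$} if there is a cuspidal representation $R(\pi)_M$ of $\GL_{\dim R}(\mathbb{A}_M)$ whose parameter at each place $w\mid v$ is the restriction of $R\circ\phi_v$ to $M_w$. In this case, $R(\pi)_M$ is tempered and
\begin{equation}\label{eq:cond}
\log C(R(\pi)_M)\ll\log(C(\pi)D_M).
\end{equation}
Indeed, the induction to $F_v$ of its parameter at $w$ is a summand of $\phi_v^{\otimes k}\otimes\operatorname{Ind}_{M_w}^{F_v}1$. At the finite places, we apply the bound of Bushnell and Henniart \cite{BH} for the conductor of a tensor product. At the archimedean places, the parameters of a tensor product are sums of those of the factors.

We write $h_k$ and $e_k$ for the functions
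\[
h_k(v^j)=\tr\Sym^k(A_\pi(v)^j),\qquad e_k(v^j)=\tr\wedge^k(A_\pi(v)^j).
\]
Over $M$, these are the coefficients of $\Sym^k(\pi)_M$ and $\wedge^k(\pi)_M$. They are bounded, and they satisfy $h_0=e_0=1$, $h_1=e_1=a_\pi$, and
\begin{equation}\label{eq:newton}
|e_n|=1,\qquad e_{n-i}=e_n\ov{e_i},\qquad \sum_{i=0}^{\min\{k,n\}}(-1)^ie_ih_{k-i}=0\quad(k\geq1).
\end{equation}

\subsection{Galois representations}

In this subsection, $F$ is an imaginary CM field, and we follow the terminology of \cite[Sections 1.4, 2.1, and 5.1]{BLGGT}. Let $\Pi$ be a regular algebraic, polarizable, cuspidal representation of $\GL_N$ over a CM field. The semisimple representation $r_\iota(\Pi)$ is totally odd and polarizable. It is de Rham, and its Hodge--Tate weights are distinct and correspond to the infinitesimal character of $\Pi$ \cite[Theorem 2.1.1]{BLGGT}. At every finite place, it matches $\Pi\otimes|\det|^{(1-N)/2}$ under the local Langlands correspondence \cite{Caraiani}. The unitary twist of $\Pi$ is tempered everywhere \cite{Caraiani,Clozel}. A representation of the form $r_\iota(\Pi)$ is called \emph{automorphic}. This notion does not depend on $\iota$.

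Let $K$ be an imaginary CM field, and let $(\varrho,\mu)$ be a totally odd, regular algebraic, polarized $\ell$-adic representation of $G_K$ of dimension $N$. We call it \emph{admissible} if $\varrho$ is potentially diagonalizable above $\ell$, the restriction of $\ov\varrho$ to $G_{K(\zeta_\ell)}$ is irreducible, $\ell\geq2(N+1)$, and $\zeta_\ell\notin K$. The next theorem is due to Barnet-Lamb, Gee, Geraghty, and Taylor.

\begin{theorem}[{\cite[Theorems 4.5.1, 4.2.1, and 5.4.1]{BLGGT}}]\label{thm:BLGGT}
\mbox{}
\begin{enumerate}[(i)]
\item Finitely many admissible representations of $G_F$, possibly for different primes, become automorphic over one finite Galois CM extension $K/F$. One may take $K$ linearly disjoint over $F$ from any given finite extension.
\item If $(\varrho,\mu)$ and $(\varrho_0,\mu)$ are admissible, $\ov\varrho\cong\ov\varrho_0$, and $\varrho_0$ is automorphic, then $\varrho$ is automorphic.
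\item Finitely many totally odd, regular, polarized, weakly compatible systems of $G_F$, each irreducible for a set of primes of density $1$, become automorphic over one finite Galois CM extension of $F$.
\end{enumerate}
\end{theorem}

Let $\mathbb{P}r$ denote the projectivization of $r$. We call a polarized $\pi\in\fF_n$ \emph{full} if the image of $\mathbb{P}r_\iota(\pi)$ is Zariski dense in $\PGL_n$ for some $\iota$. The image of every open subgroup of $G_F$ is then dense as well, and $\wt\pi$ is also full.

\begin{lemma}\label{lem:dense}
Let $n\geq2$, let $\pi\in\fF_n$ be polarized of generic weight, and put $r=r_\iota(\pi)$. The image of $\mathbb{P}r$ is dense if the reduction of $r$ satisfies \eqref{eq:large}, or if $\pi_v$ is a twist of the Steinberg representation at some $v\nmid\ell$.
\end{lemma}

\begin{proof}
Let $G$ be the identity component of the Zariski closure of $r(G_F)$. It is reductive, and it contains the Hodge--Tate cocharacters, so it is not contained in the scalars.

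Under \eqref{eq:large}, the action of $G_F$ on $\mathfrak{pgl}_n$ is irreducible, because its reduction is irreducible under $\SL_n(\mathbb{F}_\ell)$. The image of $\operatorname{Lie}G$ in $\mathfrak{pgl}_n$ is nonzero and stable, so it is everything.

In the Steinberg case, $G$ contains a unipotent element with a single Jordan block, so $G$ acts irreducibly. Let $\lambda_1,\dots,\lambda_n$ be the weights of a maximal torus of $G$. Since the weight of $\pi$ is generic, the differences $\lambda_i-\lambda_j$ with $i\neq j$ are nonzero and pairwise distinct. Thus each root space of $G$ is spanned by a single elementary matrix. The pairs $(i,j)$ that occur, together with the diagonal, form an equivalence relation, and irreducibility forces it to have one class. Hence $G\supseteq\SL_n$.
\end{proof}

\begin{lemma}\label{lem:twists}
Let $n\geq3$ and $n'\geq2$, and let $\pi\in\fF_n$ and $\pi'\in\fF_{n'}$ be full. Let $R\in\sR_n$ and $R'\in\sR_{n'}$, and suppose that $R(\pi)$ and $R'(\pi')$ are cuspidal over $M$.
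\begin{enumerate}[(i)]
\item If $R(\pi)_M=R(\pi)_M\otimes\xi$, then $\xi$ is trivial.
\item If $R=\Sym^k$, then $R(\pi)_M$ is not a twist of its contragredient.
\item Suppose that $M/F$ is Galois, $R,R'\in\{\Sym^2,\wedge^2\}$, and $R(\pi)_M\sim R'(\pi')_M$. Then either $\pi'\sim\pi$, or $n=4$ and $\pi'\sim\wt\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $R(\pi)_M=R'(\pi')_M\otimes\xi$. The archimedean parameters show that $\xi$ or $\xi|\cdot|^{1/2}$ is an algebraic Hecke character. Put $r=r_\iota(\pi)$ and $r'=r_\iota(\pi')$. For every $\iota$, the Chebotarev density theorem shows that $R\circ r$ and $R'\circ r'$ are character twists of one another on $G_M$. Choose $\iota$ so that $\mathbb{P}r$ has dense image.

In (i), the character $\xi$ has finite order. Since $R\circ r$ is irreducible on every open subgroup, Schur's lemma shows that $\xi$ is trivial. If (ii) failed, then the commutator subgroup of $r(G_M)$, which is dense in $\SL_n$, would preserve a nondegenerate bilinear form on $\Sym^k$. This is impossible for $n\geq3$.

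In (iii), we have $\dim R'=\dim R\geq3$, so $R$ and $R'$ embed $\PGL_n$ and $\PGL_{n'}$ in $\PGL_{\dim R}$. There is an element $g$ such that $R\circ\mathbb{P}r=g(R'\circ\mathbb{P}r')g^{-1}$ on $G_M$. Taking closures gives $R(\PGL_n)\subseteq gR'(\PGL_{n'})g^{-1}$, so $n\leq n'$. Exchanging the roles of $\pi$ and $\pi'$, with a possibly different $\iota$, gives $n=n'$. Then $R=R'$ by dimension, and $g$ normalizes $R(\PGL_n)$. It induces an automorphism $\alpha$ of $\PGL_n$ such that $\mathbb{P}r=\alpha\circ\mathbb{P}r'$ on $G_M$.

Let $\gamma\in G_F$. Since $G_M$ is normal, $\mathbb{P}r(\gamma)^{-1}\alpha(\mathbb{P}r'(\gamma))$ centralizes the dense subgroup $\mathbb{P}r(G_M)$, so it is trivial. Thus $r$ is a twist of $r'$ if $\alpha$ is inner, and a twist of its dual if $\alpha$ is outer. The twisting character is de Rham, so it comes from a Hecke character. Strong multiplicity one gives $\pi'\sim\pi$ in the first case and $\pi'\sim\wt\pi$ in the second. In the second case, $R$ is a self-dual representation of $\SL_n$, which forces $R=\wedge^2$ and $n=4$.
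\end{proof}

\section{Preliminaries for the proof of Theorem \ref{thm:main}}

Both main theorems follow from the next result.

\begin{theorem}\label{thm:K}
Let $F$ be an imaginary CM field, $n\geq3$, and $n'\geq2$. Let $\pi\in\fF_n$ and $\pi'\in\fF_{n'}$ be full. Let $K/F$ be a finite Galois extension over which $R(\pi)$ and $R'(\pi')$ are cuspidal for all $R\in\sR_n$ and $R'\in\sR_{n'}$. There exists $c_3=c_3(n,n',[K:\Q])>0$ such that for all $\chi\in\fF_1$,
\[
L(\sigma,\pi\times(\pi'\otimes\chi))\neq0,\qquad\sigma\geq1-c_3/\log(C(\pi)C(\pi')C(\chi)D_K).
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:twist} assuming Theorem \ref{thm:K}]
The representations in question are full by Lemma \ref{lem:dense}, so it remains to construct $K$.

Let $\pi\in\fF_n$ be polarized of generic weight, put $r=r_\iota(\pi)$, and let $R\in\sR_n$ have degree $k$. Because the weight is generic, $R\circ r$ has distinct Hodge--Tate weights. The symmetric pairing that polarizes $r$ induces a symmetric pairing on $R\circ r$. Hence $(R\circ r,\mu)$ is totally odd and polarized, where $\mu$ is the totally odd extension to the maximal totally real subfield of $F$ of the $k(1-n)$-th power of the cyclotomic character. Note that $\mu$ does not depend on $\pi$. If $R\circ r|_{G_K}\cong r_\iota(\Pi)$, then the unitary twist of $\Pi$ is $R(\pi)_K$. At the finite places this is local-global compatibility, and at the archimedean places it follows from the Hodge--Tate weights and temperedness.

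In the setting of Theorem \ref{thm:twist}, Lemma \ref{lem:dense} shows that $R\circ r_\iota(\pi)$ and $R'\circ r_\iota(\pi')$ are irreducible for all but finitely many $\ell$. Theorem \ref{thm:BLGGT}(iii) provides $K$.

Now let $\pi\in\sH(\ov r)$, with $\iota$ as in the definition of $\sH(\ov r)$. We check that $(R\circ r,\mu)$ is admissible. First, $2(\dim R+1)\leq2\binom{2n}{n+1}+2\leq4^n<\ell$. Second, $\SL_n(\mathbb{F}_\ell)$ is perfect, so it lies in $\ov r(G_{F(\zeta_\ell)})$, and it acts absolutely irreducibly through $R$ because $k<\ell$. Third, $R$ induces a morphism of crystalline lifting spaces. This morphism carries each irreducible component into an irreducible component and carries sums of characters to sums of characters, so $R\circ r$ is potentially diagonalizable.

We may assume that $\sH=\sH(\ov r)$ and $\sH'=\sH(\ov r')$ are nonempty. Let $\ell$ and $\ell'$ be their primes, and fix members $\pi_0\in\sH$ and $\pi_0'\in\sH'$. Apply Theorem \ref{thm:BLGGT}(i) to the admissible representations obtained from $\pi_0$ and $\pi_0'$ as $R$ and $R'$ vary. Choose $K$ linearly disjoint from the field generated by $\zeta_\ell$, $\zeta_{\ell'}$, and the fixed fields of $\ker\ov r$ and $\ker\ov r'$. For every member of $\sH$ or $\sH'$, the corresponding representations remain admissible over $K$, so they are automorphic by Theorem \ref{thm:BLGGT}(ii). Thus a single field $K$ serves for all of $\sH\times\sH'$.
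\end{proof}

\subsection{Earlier work}

The proofs in \cite{HL,HR,RW,Thorner,TZ} construct one Dirichlet series with nonnegative coefficients, which would vanish at an exceptional zero to an order exceeding that of its pole at $s=1$. For $L(s,\pi\times\wt\pi)$, this construction starts from the automorphy of the adjoint lift of $\pi$. That lift is known for $n=2$, and recently for $n=3$ \cite{Gan}, but not for general $\pi$ with $n\geq4$. Thorner \cite{ThornerST} obtained his results for Hilbert modular forms from automorphy theorems for Galois representations. In higher rank, Theorem \ref{thm:BLGGT} does not apply to the adjoint, where the Hodge--Tate weight $0$ has multiplicity $n-1$.

We use an exceptional zero in a different way. As in \cite{ThornerPower}, where the idea is traced to Bombieri, it forces a linear relation among Hecke eigenvalues at most primes in a long range. For $L(s,\pi\times\wt\pi)$, the relation says that the trace of the Satake parameter is nearly zero. Such a relation passes to any extension of bounded degree by \eqref{eq:up}, so potential automorphy suffices and no descent is needed.

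We then show, in three steps, that the trace cannot be nearly zero.
\begin{enumerate}
\item Comparing symmetric and exterior powers shows that all odd coefficients of the characteristic polynomial are nearly zero. This settles odd $n$.
\item For even $n$, the Satake parameters now resemble those of a representation induced from a quadratic extension. The middle exterior power is essentially self-dual, and one of its two square $L$-functions shows that the even coefficients, other than the first and last, are nearly zero too. The use of a square $L$-function goes back to the appendix of \cite{HL}.
\item The trace of $\Sym^n$ is then nearly the negative of the determinant. This is impossible because $\Sym^n$ is not essentially self-dual.
\end{enumerate}

\subsection{The key lower bound}

We keep the notation of Section \ref{sec:means}. Given a parameter $\eta\in[\eps,1]$, we write $o(1)$ for a quantity that is $O(\eta^\kappa)$, where $\kappa>0$ depends only on $n$. For bounded functions $f$ and $g$ over $M$, we write
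\[
f\approx g\qquad\text{if}\qquad E_M(|f-g|)=o(1).
\]
Such relations may be added, conjugated, and multiplied by bounded functions. By the Cauchy--Schwarz inequality, $|f|^2\approx0$ implies that $f\approx0$. We use these rules only a bounded number of times. By Lemma \ref{lem:mass}, the relation $1\approx0$ implies that $\eta\gg1$.

\begin{lemma}\label{lem:equal}
Let $\tau$ and $\tau'$ be controlled, and suppose that they are not twists of one another (for example, because their ranks differ). If $a_\tau\approx a_{\tau'}$, then $a_\tau\approx0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:RS} with $P=0$ gives $E_M(|a_\tau|^2)=\re E_M(a_\tau\ov{a_{\tau'}})+o(1)\leq o(1)$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $F$ be any number field and $n\geq3$. Let $\pi\in\fF_n$ be controlled, and let $M/F$ be a finite extension with $\log D_M\ll\log Q$. Suppose that $\Sym^k(\pi)$ and $\wedge^k(\pi)$ are cuspidal over $M$ for $1\leq k\leq n$, and that $\Sym^n(\pi)_M$ is not a twist of its contragredient. Then
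\[
E_M(|a_\pi|)+\eps\gg1.
\]
\end{proposition}

\begin{proof}
Put $\eta=E_M(|a_\pi|)+\eps$. We may assume that $\eta\leq1$, and then $e_1=h_1\approx0$. Since $|e_n|=1$, it suffices to prove that $e_n\approx0$. The lifts of $\pi$ are controlled by \eqref{eq:cond}.

\emph{Step 1.} We claim that $e_k\approx h_k\approx0$ for all odd $k\leq n$. Let $k\geq3$ be odd, and assume the claim for smaller odd indices. If $0<i<k$, then one of $i$ and $k-i$ is odd and less than $k$, so $e_ih_{k-i}\approx0$. The last identity in \eqref{eq:newton} therefore reduces to $h_k\approx e_k$. The representations $\Sym^k(\pi)_M$ and $\wedge^k(\pi)_M$ have different ranks, so Lemma \ref{lem:equal} proves the claim. If $n$ is odd, then we are done.

\emph{Step 2.} Let $n=2m$. For $A\in\mathrm{U}(n)$, comparing the coefficients of $X^n$ in
\[
\det(1-X^2A^2)=\det(1-XA)\det(1+XA)
\]
gives
\[
(-1)^m\tr\wedge^m(A^2)=\sum_{i=0}^n(-1)^i\tr\wedge^i(A)\tr\wedge^{n-i}(A)=\det(A)\sum_{i=0}^n(-1)^i|\tr\wedge^i(A)|^2.
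\]
Let $\tau=\wedge^m(\pi)_M$, and let $\xi$ be the inverse of the character $\wedge^n(\pi)_M$. Then $\wt\tau=\tau\otimes\xi$, and
\[
a_\xi\big(a_\tau^2+(-1)^ma_\tau^{(2)}\big)=|e_m|^2+\sum_{i=0}^n(-1)^i|e_i|^2.
\]
By Lemma \ref{lem:square}, the mean of this function is at most $2+O(\eps)$. By Lemma \ref{lem:mass}, the terms $i=0$ and $i=n$ already contribute $2+O(\eps)$. After discarding the first term $|e_m|^2$, we obtain
\[
\sum_{\substack{0<i<n\\i\text{ even}}}E_M(|e_i|^2)\leq\sum_{\substack{0<i<n\\i\text{ odd}}}E_M(|e_i|^2)+O(\eps)=o(1).
\]
Hence $e_i\approx0$ for all $0<i<n$.

\emph{Step 3.} Now \eqref{eq:newton} with $k=n$ gives $h_n\approx-e_n$, and so $h_n\approx e_n^2\,\ov{h_n}$. The right side is the coefficient function of a controlled twist of the contragredient of $\Sym^n(\pi)_M$. Lemma \ref{lem:equal} shows that $h_n\approx0$. Therefore $e_n\approx0$.
\end{proof}

\section{Proof of Theorem \ref{thm:K}: the cases where $\pi'\not\sim\wt\pi$}

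In this section and the next, let $Q=C(\pi)C(\pi')C(\chi)D_K$. Let $S$ consist of the places above $2$ and $\infty$ and those at which $\pi$, $\pi'$, or $\chi$ is ramified. Put
\[
\pi''=\wt\pi'\otimes\ov\chi,\qquad a=a_\pi,\qquad b=a_{\pi''}.
\]
Suppose that $L(s,\pi\times\wt\pi'')=L(s,\pi\times(\pi'\otimes\chi))$ has a real zero
\[
\beta\geq1-\eps\delta=1-\eps^2/\log Q.
\]
We will reach a contradiction when $\eps$ is sufficiently small in terms of $n$, $n'$, and $[K:\Q]$. This proves Theorem \ref{thm:K} with $c_3=\eps^2$.

We have $\beta<1$, so the term $\rho=\beta$ in \eqref{eq:RS} equals $1+O(\eps)$. By Lemma \ref{lem:twists}(ii), Proposition \ref{prop:key} applies to $\pi$ with $M=K$.

Assume in this section that $\pi''\not\sim\pi$. Lemma \ref{lem:RS} gives
\[
E_F(|a+b|^2)=E_F(|a|^2)+E_F(|b|^2)+2\re E_F(a\ov b)\leq1+1-2+O(\eps).
\]
We use the notation $\approx$ with $M=K$ and $\eta=\eps$. By \eqref{eq:up},
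\begin{equation}\label{eq:relation}
a\approx-b.
\end{equation}

\subsection{$n\neq4$ or $\pi''\not\sim\wt\pi$}

Over $K$, the function $a^2$ is the sum of the coefficients of $\Sym^2(\pi)_K$ and $\wedge^2(\pi)_K$, and likewise for $b^2$ and $\pi''$. Apply Lemma \ref{lem:twists}(iii) to $\pi$ and $\wt\pi'$. It shows that neither of the two lifts of $\pi$ is a twist of either of the two lifts of $\pi''$. Four applications of Lemma \ref{lem:RS} give $\re E_K(a^2\ov b^{\,2})\leq O(\eps)$. On the other hand, $a^2\ov b^{\,2}\approx|a|^4$ by \eqref{eq:relation}. Hence $a\approx0$, which contradicts Proposition \ref{prop:key} for small $\eps$.

\subsection{$n=4$ and $\pi''=\wt\pi\otimes\psi$}\label{sec:four}

Here the two exterior squares are twists of one another, so we need a further argument. Each $\psi_v$ is a summand of the parameter of $\pi_v\times\pi''_v$, so $\psi$ is controlled. We also write $\psi$ for $a_\psi$, and we put $\langle f,g\rangle=\re E_K(f\ov g)$.

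We first claim that
\begin{equation}\label{eq:orth}
\langle h_2,e_2\rangle=O(\eps).
\end{equation}
By Lemma \ref{lem:twists}(ii), the functions $h_2$, $e_2$, and $e_4\ov{h_2}$ belong to three controlled representations, no two of which are twists of one another. Since $e_4\ov{e_2}=e_2$, we have $\langle e_4\ov{h_2},e_2\rangle=\langle h_2,e_2\rangle$. Suppose that the Rankin--Selberg $L$-function with coefficients $h_2\ov{e_2}$ has a zero $\rho$ with $|1-\rho|\leq\eps_0^2/\log Q$. Lemma \ref{lem:RS}, with $\eps_0$ in place of $\eps$, would give
\[
0\leq E_K(|h_2+e_2+e_4\ov{h_2}|^2)\leq3-4+O(\eps_0).
\]
This is false for a suitable $\eps_0\gg1$. So there is no such zero, and the last assertion of Lemma \ref{lem:RS} proves \eqref{eq:orth}.

Put $h_2'=\psi^2\ov{h_2}$ and $e_2'=\psi^2\ov{e_2}$. Squaring \eqref{eq:relation} gives $h_2-h_2'\approx e_2'-e_2$. Since $\langle h_2',e_2'\rangle=\langle h_2,e_2\rangle$, it follows that
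\[
E_K(|h_2-h_2'|^2)=\langle h_2,e_2'\rangle+\langle h_2',e_2\rangle-2\langle h_2,e_2\rangle+o(1)\leq o(1),
\]
by Lemma \ref{lem:RS} and \eqref{eq:orth}. Lemmas \ref{lem:equal} and \ref{lem:twists}(ii) now show that $h_2\approx0$.

Put $x=|e_1|^2$. We have $e_2\approx e_1^2$, and therefore $e_2=e_4\ov{e_2}\approx e_4\ov{e_1}^{\,2}$. Since $e_3=e_4\ov{e_1}$, this gives $e_1e_2\approx xe_3$; also, $e_1e_3=xe_4$. By \eqref{eq:newton},
\begin{align*}
h_3&=e_1h_2-e_2e_1+e_3\approx(1-x)e_3,\\
h_4&=e_1h_3-e_2h_2+e_3e_1-e_4\approx-(1-x)^2e_4.
\end{align*}
Thus $h_4\approx e_4^2\,\ov{h_4}$, and Lemmas \ref{lem:equal} and \ref{lem:twists}(ii) give $h_4\approx0$. Consequently $x\approx1$ and $h_3\approx0$. Finally, \eqref{eq:relation} reads $e_1\approx-\psi\ov{e_1}$, so
\[
h_5=e_1h_4-e_2h_3+e_3h_2-e_4e_1\approx-e_4e_1\approx\psi e_3.
\]
The representations $\Sym^5(\pi)_K$ and $\wedge^3(\pi)_K$ have different ranks, so Lemma \ref{lem:equal} gives $e_3\approx0$. But $|e_3|^2=x\approx1$. Hence $1\approx0$, which is impossible for small $\eps$.

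\section{Proof of Theorem \ref{thm:K}: the remaining cases}

Now let $\pi''=\pi\otimes\ov\psi$, so that $\beta$ is a zero of $L(s,\pi\times(\wt\pi\otimes\psi))$. As in Section \ref{sec:four}, the character $\psi$ is controlled.

\subsection{$\psi=|\cdot|^{it}$}

We have $\log(|t|+3)\ll\log Q$. If $t\neq0$, then Proposition \ref{prop:known}(iii) excludes the zero $\beta+it$ of $L(s,\pi\times\wt\pi)$ for small $\eps$. If $t=0$, then Lemma \ref{lem:RS} gives $E_F(|a|^2)\leq1-1+O(\eps)$. By \eqref{eq:up} and the Cauchy--Schwarz inequality, $E_K(|a|)\ll\eps^{1/2}$. This contradicts Proposition \ref{prop:key}.

\subsection{$\psi$ is not a power of $|\cdot|$}

By Lemma \ref{lem:twists}(i) with $M=F$ and $R=\Sym^1$, the representation $\pi$ has no nontrivial self-twist. Hence $L(s,\pi\times(\wt\pi\otimes\psi))$ is entire, and Lemma \ref{lem:RS} gives
\[
0\leq E_F\big(|a|^2(3+4\re\psi+\re\psi^2)\big)\leq3-4+P+O(\eps).
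\]
Here $P=\delta^2/(\delta^2+4t^2)$ if $\psi^2=|\cdot|^{2it}$, and $P=0$ if there is no such $t$. For small $\eps$, it follows that $\psi=\psi_0|\cdot|^{it}$, where $\psi_0$ is a nontrivial quadratic character and $t^2\ll\eps\delta^2$.

The point $\beta+it$ is a zero of $L(s,\pi\times(\wt\pi\otimes\psi_0))$, and
\[
\re\frac{\delta}{1+\delta-\beta-it}=1+O(\eps).
\]
Let $F_0/F$ be the quadratic extension attached to $\psi_0$. It is unramified outside $S$, so Lemma \ref{lem:RS} gives
\[
E_{F_0}(|a|^2)=E_F\big((1+\psi_0)|a|^2\big)\ll\eps.
\]
Put $M=KF_0$. Then $[M:K]\leq2$ and $\log D_M\ll\log Q$, and \eqref{eq:up} gives $E_M(|a|)\ll\eps^{1/2}$.

By Lemma \ref{lem:twists}(i), no $R(\pi)_K$ with $R\in\sR_n$ has a nontrivial self-twist. Its base change to $M$ is therefore cuspidal \cite[Chapter 3, Theorems 4.2 and 5.1]{AC}. By Lemma \ref{lem:twists}(ii), Proposition \ref{prop:key} applies over $M$, and we have a contradiction for small $\eps$. This completes the proof of Theorem \ref{thm:K}.\qed

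\subsection{Proof of Corollary \ref{cor}}

Implied constants now depend on the families. Put $L(s)=L(s,\pi\times(\pi'\otimes\chi))$, $Q=C(\pi)C(\pi')C(\chi)$, and $\sigma_1=1+1/\log Q$. Let $p=1$ if $\pi'=\wt\pi$ and $\chi$ is trivial, and let $p=0$ if $L(s)$ is entire.

Apply Theorem \ref{thm:main} to the characters $\chi|\cdot|^{it}$ with $|t|\leq1$. It shows that every zero of $L(s)$ satisfies $|1-\rho|\gg1/\log Q$. By Lemma \ref{lem:RS},
\[
\re\frac{L'}{L}(\sigma)+\frac{p}{\sigma-1}\ll\log Q,\qquad1<\sigma\leq\sigma_1.
\]
Integrating over $(1,\sigma_1]$, we find that
\[
\lim_{\sigma\to1^+}(\sigma-1)^p|L(\sigma)|\asymp(\log Q)^{-p}|L(\sigma_1)|.
\]
Temperedness gives $\zeta_F(\sigma_1)^{-nn'}\leq|L(\sigma_1)|\leq\zeta_F(\sigma_1)^{nn'}$, and $\zeta_F(\sigma_1)\ll\log Q$. When $p=1$, we also have $L(\sigma_1)\geq1$, because $\log L(s,\pi\times\wt\pi)$ has nonnegative Dirichlet coefficients \cite{HR}. The stated bounds follow.\qed

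\end{document}
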